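\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Otilde}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\head}[1]{\medskip\noindent\textbf{\textsf{#1}}}

\title{Thorup--Zwick Distance Oracles under Polynomially Many Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An \emph{$f$-distance sensitivity oracle} ($f$-DSO) for an undirected weighted graph $G$ with $n$ vertices is queried with two vertices and a set $F$ of at most $f$ failures, and it estimates their distance in $G-F$. Without failures, Thorup and Zwick [JACM 2005] achieve stretch $2k-1$ in space $O(kn^{1+1/k})$, which is tight under the girth conjecture. For large $f$, the best oracles with comparable space and fast queries have stretch $O(k^4)$ for edge failures [Haeupler, Long, Roeyskoe, and Saranurak 2026] and stretch polynomial in $k$ for vertex failures [Long 2026].

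We show that the Thorup--Zwick trade-off survives polynomially many failures. For every integer $k \ge 1$ and every $\delta>0$, there is an $\alpha>0$ and an oracle for $n^{\alpha}$ vertex and edge failures with stretch $(2k-1)(1+\eps)$, space $O(n^{1+1/k+\delta})$, query time $O(n^{\delta})$, and polynomial preprocessing time. Here $\eps$ may be as small as $n^{-\alpha}$. For $f=n^{o(1)}$, the space is $n^{1+1/k+o(1)}$ and the query time is $n^{o(1)}$.

The construction resembles the diameter oracles of Bilò, Cohen, Friedrich, and Schirneck [MFCS 2021], who merge the fault-tolerant trees of all vertex pairs into one table. We show that a few pivots per table cell reduce the depth of these trees from $f$ to a constant.
\end{abstract}

\section{Introduction}

The table of all distances in a network is often too large to keep, so one stores a data structure that approximates it. Thorup and Zwick~\cite{TZ05} showed that, for any integer $k\ge1$, the distances of an undirected graph with $n$ vertices can be approximated within a factor $2k-1$ using $O(kn^{1+1/k})$ space and $O(k)$ time per query. Under the girth conjecture of Erd\H{o}s, any factor below $2k+1$ requires $\Omega(n^{1+1/k})$ bits.

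We study this trade-off in networks whose components can fail. An \emph{$f$-distance sensitivity oracle} ($f$-DSO) for a graph $G$ receives two vertices $s,t$ and a set $F$ of at most $f$ vertices and edges. It has \emph{stretch} $\sigma$ if its answer lies between $d(s,t,F)$ and $\sigma\cdot d(s,t,F)$, where $d(s,t,F)$ is the distance in $G-F$. Besides the stretch, the quantities of interest are the space, the query time, and the number of failures that can be tolerated.

\head{Question 1 -- stretch vs.\ space for many failures.}
Can an oracle with fast queries tolerate a large number of failures and still have the stretch and space of Thorup and Zwick? Baswana and Khanna~\cite{BK13} achieved this, up to a factor $1+\eps$ in the stretch, for one failing vertex in an unweighted graph. For $f$ edge failures, Chechik, Langberg, Peleg, and Roditty~\cite{CLPR12} obtained space $\Otilde(fkn^{1+1/k})$, but their stretch $(8k-2)(f+1)$ grows with $f$. Haeupler, Long, Roeyskoe, and Saranurak~\cite{HLRS26} recently gave an oracle with stretch $O(k^4)$, space $\Otilde(f^4n^{1+1/k})$, and query time $\Otilde(f^5n^{1/k})$. Long~\cite{Long26} carried this kind of trade-off, with stretch polynomial in $k$, over to vertex failures. We answer the question affirmatively for both types of failures.

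\begin{theorem}\label{thm:main}
For every integer $k\ge1$ and every $0<\delta\le1/2$, there is a constant $\alpha=\delta^{2^{O(k)}}>0$ with the following property. Let $G$ be an undirected graph with $n$ vertices, $m$ edges, and weights in $[1,W]$. Let $0<\eps\le1$, and suppose that $f$, $1/\eps$, and $\log W$ are at most $n^{\alpha}$. Then $G$ has an $f$-DSO for vertex and edge failures with stretch $(2k-1)(1+\eps)$, space $O(n^{1+1/k+\delta})$, query time $O(n^{\delta})$, and preprocessing time $O(mn^{1+1/k+\delta})$.

The preprocessing is randomized. The oracle never underestimates a distance, and with high probability the stretch bound holds for all queries simultaneously.
\end{theorem}

By the lower bound of Thorup and Zwick, which needs no failures at all, the space is optimal up to the factor $n^{\delta}$. For $k\ge2$ and $\delta<\frac1{k(k-1)}$, the same bound shows that no stretch below $2k-1$ is possible in this space. Both statements assume the girth conjecture, and both are unconditional for $k\le3$. For example, Theorem~\ref{thm:main} gives stretch $3+\eps$ in space $O(n^{3/2+\delta})$ under $n^{\Omega(1)}$ vertex failures.

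\head{Question 2 -- dependence on the number of failures.}
The known oracles that combine a stretch close to $1$ or $3$ with sublinear query time pay a factor exponential in $f$, either in the space or in the query time~\cite{BCC23,CCFK17,DG24,DGR21,DR22}. Is that necessary? Theorem~\ref{thm:main} shows that a polynomial suffices.

\begin{corollary}\label{cor:poly}
Fix $k\ge1$ and $\eps>0$, and let the weights be polynomially bounded. For every $\delta>0$ there is a constant $c$ such that, for all $f \ge 1$, there is an $f$-DSO with stretch $2k-1+\eps$, space $O(f^cn^{1+1/k+\delta})$, and query time $O(f^cn^{\delta})$. For $f=n^{o(1)}$, the same stretch is achieved with space $n^{1+1/k+o(1)}$ and query time $n^{o(1)}$.
\end{corollary}

Our exponent $c$ is doubly exponential in $k$. The results of~\cite{HLRS26,Long26} therefore remain preferable if $k$ grows with $n$ or if $f$ is a large power of $n$. They also provide labeling schemes, which our construction does not.

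\head{Question 3 -- depth of fault-tolerant trees.}
A fault-tolerant tree~\cite{CCFK17} stores a shortest path and has one child for each way in which that path can fail. Its depth is $f$, which causes the exponential dependence. Can the depth be made independent of $f$?

Our answer resembles a construction that Bilò, Cohen, Friedrich, and Schirneck~\cite{BCFS21} used to report the diameter under edge failures. They merge the trees of all vertex pairs into one table indexed by sets of failures, so that a query only inspects the subsets of $F$. We observe that the merged table can be balanced. In each cell, whatever lies on too many stored paths is declared a pivot, and later paths avoid it. The number of pairs per cell then drops polynomially with each level, and the depth becomes constant. The price is that the table only accounts for paths that avoid a small set of pivots determined by $F$. In Section~\ref{sec:color} we prove this and show that the Thorup--Zwick query can be run on a nested sequence of such tables with no loss in stretch.

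The table is small only if each path can fail in few ways. Here we use an idea of~\cite{BCFS21}: a pivot does not have to lie on the replacement path, as long as its distance from the path in $G-F$ is a small fraction of the length to be estimated. This lets us treat a whole cluster of small radius as one unit of failure, and a path meets only few clusters (Section~\ref{sec:vertex}). Section~\ref{sec:edge} reduces edge failures to vertex failures.

\subsection{Related Work}

\noindent\textbf{\textsf{Oracles with at least quadratic space.}}
Chechik, Cohen, Fiat, and Kaplan~\cite{CCFK17} achieve stretch $1+\eps$ under edge failures in space $O(n^2(\log n/\eps)^f f\log W)$. Duan, Gu, and Ren~\cite{DGR21} handle vertex failures in space $n^{2+\delta}(\log n/\eps)^{O(f)}\log W$. The exact oracles of Duan and Ren~\cite{DR22} and of Dey and Gupta~\cite{DG24} have query times that are superexponential in $f$. Those of Weimann and Yuster~\cite{WY13} and of van den Brand and Saranurak~\cite{BS19} need at least linear time per query.

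\head{Oracles with subquadratic space.}
For a constant number of edge failures in unweighted graphs, Bilò et al.~\cite{BCC23} obtained stretch $3+\eps$ with space $n^{2-\gamma/(f+1)+o(1)}$ and query time $O(n^{\gamma})$, where $0<\gamma<1/2$. This was later generalized to a transformation of static oracles~\cite{BCC24}. The oracle in~\cite{BCC23b} has stretch $2k-1$ for $o(\log n/\log\log n)$ edge failures, but its query time is superlinear in $n$.

\head{Techniques.}
Setting aside congested vertices is a standard step in dynamic all-pairs shortest paths~\cite{ACK17,PW20}, and a related separation of frequent and rare elements is used for subset queries~\cite{CIP02}. Our treatment of failing vertices of high degree follows the hierarchy of Duan and Pettie~\cite{DP10}, which Duan, Gu, and Ren~\cite{DGR21} adapted to distances. Euler-tour intervals are also used in~\cite{DP10}. Rerouting a path recursively through nearby known vertices goes back to~\cite{CCFK17}. Avoiding failures by restricting to one of few subgraphs is the approach of~\cite{DK11,WY13}, and Karthik and Parter~\cite{KP21} derandomized it by hashing.

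\section{Preliminaries}

The input $G=(V,E)$ is an undirected graph with weights $w\colon E\to[1,W]$. We may assume that it is connected. The length $|P|$ of a path or walk $P$ is its total weight, and $P[x..y]$ is the subpath from $x$ to $y$. We write $d(s,t,F)$ for the distance of $s$ and $t$ in $G-F$, and we assume $s,t\notin F$. Space is measured in words, each of which holds a vertex name or a length. The $\Otilde$-notation hides polylogarithmic factors in the number of vertices. \emph{With high probability} (w.h.p.) means with probability at least $1-n^{-c}$ for any constant $c$ chosen in advance. The parameters $k,\beta,\gamma,\delta$ are constants, and graphs are assumed to be sufficiently large in terms of them. Dictionaries are implemented as balanced search trees.

\subsection{Two Known Tools}

\begin{lemma}[Sparse covers~\cite{ABCP98,AP90}]\label{lem:cover}
There is a $\kappa=\mathrm{polylog}(n)$ such that, for every undirected weighted graph with at most $n$ vertices and $m$ edges and every $r>0$, one can compute in time $\Otilde(mn)$ a family of vertex sets, called \emph{clusters}, with the following properties. Every ball of radius $r$ is contained in a cluster. Every vertex lies in at most $\kappa$ clusters. The subgraph induced by a cluster has a rooted spanning tree of weighted depth at most $\kappa r$.
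\end{lemma}

\begin{lemma}[Folklore]\label{lem:hash}
For every positive integer $b \le \mathrm{poly}(n)$ and every universe $\{1,\dots,u\}$ with $u\le\mathrm{poly}(n)$, there is a family of $\Otilde(b)$ maps, each with $\Otilde(b)$ values, such that for any $b$ pairs of distinct elements some map separates all of these pairs.
\end{lemma}

\begin{proof}
Take the residues modulo the first $b\lceil\log_2u\rceil+1$ primes. The difference of a pair is divisible by at most $\log_2u$ of them.
\end{proof}

\section{Color Failures}\label{sec:color}

We first solve an abstract problem in which each path can fail in only few ways. A \emph{colored graph} $H$ is an undirected multigraph with non-negative edge weights in which every node either has exactly one color or is an uncolored \emph{terminal}. Let $N$ be an upper bound on the number of nodes, and let $m_H$ be $N$ plus the number of edges.

An edge is a \emph{switch} unless it joins two nodes of the same color. In particular, all edges at terminals are switches. A walk between terminals with at most $h$ switches sees at most $h$ colors. A walk \emph{avoids} a set $Y$ of colors if none of its nodes has a color in $Y$. We let $d_Y(x,y)$ be the minimum length of an $x$-$y$-walk avoiding $Y$, and $d^h_Y(x,y)$ the minimum over those walks that also have at most $h$ switches. For a set $R$ of nodes, $d^h_Y(x,R)=\min_{y\in R}d^h_Y(x,y)$. A walk attaining this value is found in time $\Otilde(hm_H)$ by running Dijkstra's algorithm on $h+1$ copies of $H$.

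\subsection{Merged Fault-Tolerant Trees of Constant Depth}

A \emph{request} $(x,R)$ consists of a terminal $x$ and (the name of) a set $R$ of terminals.

\begin{lemma}\label{lem:table}
Let $0<\gamma\le1$, let $h\le N^{\gamma}$ be a positive integer, and let $\cQ$ be a set of at most $N^3$ requests. There is a deterministic data structure with space $O(|\cQ|N^{6\sqrt\gamma})$ and preprocessing time $\Otilde(m_H|\cQ|N^{6\sqrt\gamma})$ that supports the following operations.
\begin{enumerate}
\item Given a set $Y$ of at most $N^{\gamma}$ colors, it computes in time $O(N^{7\sqrt\gamma})$ a set $M(Y)\supseteq Y$ of at most $N^{7\sqrt\gamma}$ colors.
\item Afterwards, it answers any request $(x,R)\in\cQ$ in time $\Otilde(N^{2\gamma})$ with a value $\lambda\le d^h_{M(Y)}(x,R)$. If $\lambda$ is finite, it also reports a terminal $a\in R$ such that some $x$-$a$-walk of length $\lambda$ avoids $Y$ and has at most $h$ switches.
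\end{enumerate}
\end{lemma}

The point of the lemma is that the single set $M(Y)$ serves all requests.

\begin{proof}
Set $b=\lfloor N^{\gamma}\rfloor$, $K=\lceil N^{\sqrt\gamma}\rceil$, and $D=\lceil3/\sqrt\gamma\,\rceil\le4/\sqrt\gamma$. Then $|\cQ|\le K^D$, and both $h^D$ and $b^D$ are at most $N^{4\sqrt\gamma}$.

\emph{Construction.} We build a table whose cells are indexed by sequences $\sigma$ of at most $D$ colors. Cell $\sigma$ is responsible for a set $\cQ_\sigma$ of at most $K^{D-|\sigma|}$ requests, and it exists only if this set is non-empty. The empty sequence is responsible for all of $\cQ$. Each cell keeps a set $P_\sigma$ of \emph{pivot colors}, which initially consists of the colors in $\sigma$.

To \emph{make an entry} for a request $(x,R)$ means to compute a shortest walk from $x$ to $R$ that has at most $h$ switches and avoids the current set $P_\sigma$, and to store its length, its endpoint, and its set of colors. If there is no such walk, the entry has length $\infty$ and no colors.

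If $|\sigma|<D$, we make one entry for each request of $\cQ_\sigma$ in turn. For every color $c$ of the entry, we put the request into $\cQ_{\sigma c}$. As soon as $|\cQ_{\sigma c}|$ reaches $K^{D-|\sigma|-1}$, we add $c$ to $P_\sigma$. No later entry of this cell contains $c$, so $\cQ_{\sigma c}$ obeys its size bound. Each request is put into at most $h$ sets, whence at most $hK$ colors are added to $P_\sigma$.

If $|\sigma|=D$, there is a single request. We make $b+1$ entries for it, and after each of them we add all its colors to $P_\sigma$. These entries have pairwise disjoint color sets, and at most $h(b+1)\le2hK$ colors are added.

A request belongs to at most $h^i$ cells with $|\sigma|=i$. In each of them it has at most $b+1$ entries. An entry takes $O(h)$ space and $\Otilde(hm_H)$ time. This gives the bounds on the space and the preprocessing.

\emph{Queries.} Let $M(Y)$ be the union of $Y$ and the final sets $P_\sigma$ of all cells $\sigma$ that consist only of colors from $Y$. There are at most $(D+1)b^D$ such sequences, and each contributes at most $2hK$ colors outside of $Y$. Thus $M(Y)$ has size $O(N^{6\sqrt\gamma})$ and is computed in time $\Otilde(N^{6\sqrt\gamma})$.

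To answer a request, we start at the empty sequence. In a cell with $|\sigma|<D$, we return the entry of the request if it has no color in $Y$. Otherwise, we pick a color $c\in Y$ of the entry and move to the cell $\sigma c$, which is responsible for the request by construction. In a cell with $|\sigma|=D$, one of the $b+1$ entries has no color in $Y$ because $|Y|\le b$, and we return it.

The last cell $\sigma$ consists of colors from $Y$, so $P_\sigma\subseteq M(Y)$. The returned entry is optimal among the walks with at most $h$ switches that avoid some subset of $P_\sigma$. Its length is therefore at most $d^h_{M(Y)}(x,R)$.
\end{proof}

\subsection{Stretch $2k-1$ from Nested Tables}

Making every pair of terminals a request would take quadratic space. We want to store only the requests needed by the oracle of Thorup and Zwick. The difficulty is that their analysis prepends a shortest $y$-$x$-path to a stored path starting at $x$, and compares the result with the paths stored for $y$. A walk returned by Lemma~\ref{lem:table} avoids $Y$, but not necessarily $M(Y)$, so this comparison is invalid. We therefore use a separate table for each step of the query. Every table treats the pivot colors of all later steps as additional failures.

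\begin{lemma}\label{lem:tz}
For every integer $k\ge1$ and every $0<\delta\le1/2$, there is a $\gamma=\delta^{2^{O(k)}}>0$ such that, for every positive integer $h\le N^{\gamma}$, there is a data structure with space $O(N^{1+1/k+\delta})$ and preprocessing time $O(m_HN^{1+1/k+\delta})$ that supports the following operations.
\begin{enumerate}
\item Given a set $Y$ of at most $N^{\gamma}$ colors, it computes in time $O(N^{\delta})$ a set $M\supseteq Y$ of at most $N^{\delta}$ colors.
\item Afterwards, for any two terminals $x,y$, it returns in time $O(N^{\delta})$ a value between $d_Y(x,y)$ and $(2k-1)\,d^h_M(x,y)$.
\end{enumerate}
The lower bound always holds. The upper bound holds w.h.p.\ for all $Y,x,y$ simultaneously.
\end{lemma}

\begin{proof}
For $0\le j\le2k-1$, let $\gamma_j=49\,(\delta/196)^{2^j}$. This sequence is decreasing, with $\gamma_0=\delta/4$ and $\gamma_{j-1}=7\sqrt{\gamma_j}$. We set $\gamma=\gamma_{2k-1}/2$, so that $kh\le N^{\gamma_j}$ for all $j$. Let further $T=\lceil c_0N^{\delta/4}\log N\rceil$ for a large constant $c_0$, and $q=2\lceil TN^{1/k}\rceil$.

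\emph{Sampling.} Let $A_0$ be the set of terminals. For $1\le i\le k-1$, the set $A_i$ contains each element of $A_{i-1}$ independently with probability $N^{-1/k}$. Let $A_k=\emptyset$. For each $i<k$, we draw $T$ independent partitions of $A_i$. Each of them puts every element into one of $q$ \emph{buckets}, independently and uniformly.

A \emph{ball} is the set of all terminals $a$ with $d^{h'}_{Y'}(u,a)\le\lambda$, for some terminal $u$, some $h'\in\{h,2h,\dots,kh\}$, some set $Y'$ of at most $N^{\delta/4}$ colors, and some real $\lambda$. There are $N^{O(N^{\delta/4})}$ distinct balls, and they do not depend on the random choices. We claim that w.h.p.\ the following holds for every ball $B$, every $i<k$, and every $a\in A_i$.
\begin{itemize}
\item[$(\ast)$] The ball $B$ meets $A_{i+1}$, or one of the $T$ buckets of $A_i$ that contain $a$ has no other element of $B$.
\end{itemize}
Condition on $A_i$. If $|B\cap A_i|\le q/2$, each partition separates $a$ from the rest of $B$ with probability at least $1/2$, so $(\ast)$ fails with probability at most $2^{-T}$. If $|B\cap A_i|>q/2$ and $i\le k-2$, then $B$ misses $A_{i+1}$ with probability at most $(1-N^{-1/k})^{q/2}\le e^{-T}$. Finally, $A_{k-1}$ has expected size at most $N^{1/k}$, so by a Chernoff bound it has more than $q/2$ elements with probability at most $2^{-T}$. A union bound proves the claim.

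\emph{Construction.} We build tables $S_1,\dots,S_{2k-1}$ with Lemma~\ref{lem:table}, where $S_j$ uses the parameter $\gamma_j$.
\begin{itemize}
\item For $0\le i\le k-1$, the table $S_{2i+1}$ allows $(i+1)h$ switches. It holds the requests $(u,R)$ for all terminals $u$ and all buckets $R$ of the $T$ partitions of $A_i$.
\item For $0\le i\le k-2$, the table $S_{2i+2}$ allows $(i+1)h$ switches. It holds the requests $(u,A_{i+1})$ for all terminals $u$.
\end{itemize}
Every terminal also stores the names of its buckets. Each table has at most $NTq=\Otilde(N^{1+1/k+\delta/2})$ requests, which is less than $N^3$. Since $6\sqrt{\gamma_j}\le\delta/4$ for $j\ge1$, the space and the preprocessing time are as claimed.

\emph{Queries.} Given $Y$, we set $Y_{2k-1}=Y$. For $j=2k-1,\dots,1$, we hand $Y_j$ to the table $S_j$ and let $Y_{j-1}$ be the set $M(Y_j)$ that it computes. By induction, $|Y_j|\le N^{\gamma_j}$. We obtain a chain
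\[
Y=Y_{2k-1}\subseteq Y_{2k-2}\subseteq\dots\subseteq Y_0
\]
and report $M=Y_0$. The table $S_j$ now returns walks that avoid $Y_j$ and are at least as short as the best admissible walk avoiding $Y_{j-1}$.

Given $x$ and $y$, we initialize $a=x$ and $\lambda=0$ and perform the rounds $i=0,\dots,k-1$. In round $i$, we ask $S_{2i+1}$ for $(y,R)$ for each of the $T$ buckets $R$ of $A_i$ that contain $a$. If some answer has endpoint $a$ and length $\lambda'$, we return $\lambda+\lambda'$. Otherwise, if $i\le k-2$, we ask $S_{2i+2}$ for $(y,A_{i+1})$, let $a$ and $\lambda$ be the endpoint and the length of the answer, and exchange $x$ and $y$. If this length is infinite, or if no round is left, we return $\infty$. These are $O(T)$ requests, and they take time $\Otilde(N^{3\delta/4})$ in total.

\emph{Correctness.} A finite output is the total length of two walks that avoid $Y$ and lead from $x$ and from $y$ to the same terminal. It is thus at least $d_Y(x,y)$.

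For the upper bound, suppose that $d=d^h_M(x,y)$ is finite. We maintain the following invariant at the start of round $i$: we have $a\in A_i$ and $\lambda\le id$, and there is an $x$-$a$-walk of length $\lambda$ that avoids $Y_{2i}$ and has at most $ih$ switches. For $i=0$ this is the trivial walk.

Prepend to this walk a $y$-$x$-walk of length $d$ that avoids $M\supseteq Y_{2i}$ and has at most $h$ switches. We get
\[
d^{(i+1)h}_{Y_{2i}}(y,a)\le(i+1)d.
\]
Hence all $T$ answers of $S_{2i+1}$ have length at most $(i+1)d$. If one of them ends in $a$, the output is at most $(2i+1)d\le(2k-1)d$.

Otherwise, each of the $T$ buckets contains an endpoint different from $a$. All these endpoints lie in the ball
\[
B=\bigl\{a'\in A_0 : d^{(i+1)h}_{Y_{2i+1}}(y,a')\le(i+1)d\bigr\}.
\]
By $(\ast)$, the ball $B$ meets $A_{i+1}$, and in particular $i\le k-2$. The table $S_{2i+2}$ therefore returns a walk from $y$ to $A_{i+1}$ of length at most $(i+1)d$. This walk avoids $Y_{2i+2}$ and has at most $(i+1)h$ switches. After exchanging $x$ and $y$, this is the invariant for round $i+1$.
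\end{proof}

\section{Vertex Failures}\label{sec:vertex}

In this section we prove Theorem~\ref{thm:main} for failure sets $F\subseteq V$. Let $0<\beta\le1/3$ be a constant to be fixed later, and assume that $f$, $1/\eps$, and $\log W$ are at most $n^{\beta^2}$. The constants hidden in exponents of the form $O(\beta)$ are absolute.

Clusters of small radius will play the role of colors. When a replacement path runs into a cluster that is a pivot color, we want to make a short detour to a known vertex. A failing vertex of high degree may, however, break the tree of a cluster into too many parts. We deal with this first.

\subsection{Clusters, Cores, and Ports}

A \emph{layout} consists of a family of clusters $C\subseteq V$, each with a distinguished subset called its \emph{core}, and a family of non-empty vertex sets called \emph{ports}. Among the ports there is a \emph{trivial port} $\{v\}$ for every vertex $v$. Different clusters, or different ports, may be equal as sets. The next lemma is a variant of the high-degree hierarchy of~\cite{DGR21,DP10}.

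\begin{lemma}\label{lem:layout}
For every $r>0$, one can compute in time $mn^{1+O(\beta)}$ a collection of $n^{O(\beta)}$ layouts, stored in $n^{1+O(\beta)}$ space, each of which has the following properties.
\begin{enumerate}
\item[(a)] Every vertex lies in at most $n^{\beta}$ clusters and ports in total.
\item[(b)] Every path of length at most $r$ in $G$ is contained in a cluster whose core it meets.
\end{enumerate}
Given $F\subseteq V$ with $|F|\le f$, one can select in time $n^{O(\beta)}$ a layout and declare $n^{O(\beta)}$ of its ports \emph{broken} such that the following holds.
\begin{enumerate}
\item[(c)] An unbroken port is disjoint from $F$, and any two of its vertices have distance at most $2\kappa r$ in $G-F$. A trivial port $\{v\}$ is broken only if $v\in F$.
\item[(d)] For any cluster, one can list in time $n^{O(\beta)}$ unbroken ports that together contain all vertices of its core outside of $F$.
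\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta=\lceil n^{2\beta}\rceil+1$. For a set $U\subseteq V$, we define sets $Z_0\subseteq\dots\subseteq Z_{f+1}$ and families $\mathcal C_0,\dots,\mathcal C_f$ of clusters, starting with $Z_0=\emptyset$. The family $\mathcal C_j$ is the cover of $G-Z_j$ from Lemma~\ref{lem:cover} with radius $r$. The core of a cluster $C$ is $C\cap U$. We discard the clusters with an empty core and prune each remaining tree to the minimal subtree that contains the core. The set $Z_{j+1}$ consists of $Z_j$ and all vertices that have degree larger than $\Delta$ in one of the pruned trees.

A tree with $p$ leaves has at most $p/(\Delta-1)$ vertices of degree larger than $\Delta$. All leaves of the pruned trees are in $U$, and each vertex is in at most $\kappa$ of the trees. For $j\le f$, it follows that
\[
|Z_j|\le f\kappa|U|/(\Delta-1)\le|U|/n^{\beta}.
\]

A layout is specified by indices $j_0,\dots,j_{L-1}\in\{0,\dots,f\}$, where $L=\lfloor1/\beta\rfloor+1$. Let $U_0=V$. For each $i<L$, apply the construction above to $U=U_i$, include the family $\mathcal C_{j_i}$ in the layout as its $i$-th \emph{level}, and set $U_{i+1}=Z_{j_i}$. Then $U_L=\emptyset$. There are $(f+1)^L=n^{O(\beta)}$ layouts.

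To define the ports, take an Euler tour of each pruned tree and build a balanced binary tree of intervals over the positions of the tour. The port of an interval consists of the core vertices whose first occurrence is in that interval. Empty ports are omitted, and the trivial ports are added. A vertex lies in $O(L\kappa\log n)$ clusters and ports, which proves (a). Each layout stores, for each vertex, its clusters, its positions in the tours, and, for each level, the index $j$ (if any) for which it lies in $Z_{j+1}\setminus Z_j$. The bounds on the space and the preprocessing follow.

For (b), let $i$ be the largest index such that the path meets $U_i$. The path lies in $G-U_{i+1}$, so it is contained in a cluster $C$ of level $i$. It meets the core $C\cap U_i$.

Given $F$, we choose the indices level by level. The $f+1$ sets $Z_{j+1}\setminus Z_j$ are disjoint, so one of them has no vertex of $F$, and we take its index as $j_i$. A failing vertex is then either in $Z_{j_i}$, and so in no cluster of this level, or it has degree at most $\Delta$ in all pruned trees of this level. Thus it occurs at most $\Delta+1$ times in any tour of the layout.

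Call an interval \emph{hit} if it contains any occurrence of a failing vertex. There are $O(fL\kappa\Delta\log n)=n^{O(\beta)}$ hit intervals, and we can list them. We declare their ports broken, as well as the trivial ports of the vertices in $F$. An interval that is not hit describes a walk in the tree that avoids $F$. The tree path between any two of its vertices hence avoids $F$ too, and it has length at most $2\kappa r$. This is (c).

For (d), we list the ports of the maximal intervals of the cluster that are not hit. They cover all positions that do not hold a failing vertex. Each such interval is the whole tour or a child of a hit interval, so we find them by descending through the hit intervals.
\end{proof}

\subsection{The Oracle}

Set $J=\lceil\log_{4/3}(nW)\rceil$, $\eta=\eps/(8J)$, and $h=\lceil4\kappa/\eta\rceil+2$. Note that $h=\Otilde(n^{2\beta^2})$, so $h\le n^{\beta}$. A \emph{scale} is a power of two $\ell$ with $1\le\ell\le nW$. For each scale, let $\rho_\ell=\eta\ell$ and $r_\ell=\rho_\ell/(2\kappa)$.

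\head{Preprocessing.}
For every scale $\ell$, we compute the layouts of Lemma~\ref{lem:layout} with $r=r_\ell$. Every port $I$ receives an arbitrary \emph{representative} $z(I)\in I$.

The ports will be the terminals of colored graphs. Terminals cannot fail in Lemma~\ref{lem:tz}, so we have to exclude the broken ports in another way. Let $b=n^{O(\beta)}$ bound their number. For each layout, apply Lemma~\ref{lem:hash} to its ports and $2b$ pairs. For every map $\varphi$ of the family and any two (possibly equal) values $i,i'$, we call $\Pi=\varphi^{-1}(\{i,i'\})$ a \emph{selection}. There are $\Otilde(b^3)$ selections. A selection is \emph{clean} if it has no broken port. Any two unbroken ports lie in a common clean selection, since some map separates both of them from all broken ports.

For every scale $\ell$, layout, and selection $\Pi$, we define a colored graph $H$.
\begin{itemize}
\item For each cluster $C$ and each $v\in C$, there is a node $(v,C)$ of color $C$. It \emph{stands for} the vertex~$v$.
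\item Each port $I\in\Pi$ is a terminal. It stands for all vertices in $I$.
\item For each edge $\{u,v\}\in E$ and any two distinct nodes that stand for $u$ and $v$, respectively, there is an edge between these nodes. Its weight is $w(\{u,v\})$, plus $\rho_\ell$ for each of its endpoints that is a terminal.
\end{itemize}
By (a), $H$ has at most $N=\lceil n^{1+\beta}\rceil$ nodes, and $m_H=O(mn^{2\beta})$. We preprocess $H$ with Lemma~\ref{lem:tz}, using the switch bound $h$ and $\delta/4$ in place of $\delta$, and we keep only the resulting data structure. Let $\gamma$ be the constant provided by that lemma. We require $\beta\le\gamma/2$.

\head{Query.}
A query $(s,t,F)$ is answered in three steps.
\begin{enumerate}
\item For each scale $\ell$, select a layout with Lemma~\ref{lem:layout}. Let $Y$ be the set of its clusters that contain a vertex of $F$. We have $|Y|\le fn^{\beta}\le N^{\gamma}$. Hand $Y$ to the data structure of every clean selection, and let $M_\ell$ be the union of the sets $M$ that they report. For each cluster in $M_\ell$, call the ports listed by (d) \emph{active} at scale $\ell$.
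\item Let the set $X$ of \emph{pivots} consist of $s$, $t$, and the representatives of the active ports of all scales. For every $x\in X$, additionally make the trivial port $\{x\}$ active at every scale. All active ports are unbroken, and their representatives are in $X$.
\item Build a graph $\widehat G$ on $X$. For each scale, each clean selection, and any two ports $I,I'$ of that selection that are active at this scale, query Lemma~\ref{lem:tz} with $I$ and $I'$. Add an edge $\{z(I),z(I')\}$ whose weight is the answer. Return the distance of $s$ and $t$ in $\widehat G$.
\end{enumerate}

\head{Space and time.}
There are $n^{O(\beta)}$ combinations of a scale, a layout, and a selection. The space is therefore $n^{1+1/k+\delta/4+O(\beta)}$, and the preprocessing time is $m$ times that. W.h.p.\ all applications of Lemma~\ref{lem:tz} satisfy their upper bounds. Step~1 takes time $n^{\delta/4+O(\beta)}$, and the same expression bounds the number of pivots and of active ports. Step~3 makes $n^{\delta/2+O(\beta)}$ queries, so the query time is $n^{3\delta/4+O(\beta)}$.

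We fix $\beta=\min\{\gamma/2,c_1\delta\}$, where the absolute constant $c_1>0$ is so small that $\beta\le1/3$ and all terms $O(\beta)$ above are at most $\delta/4$. This gives the bounds of Theorem~\ref{thm:main} with $\alpha=\beta^2$.

\subsection{Stretch}

Let $\widehat d$ denote the distance in $\widehat G$.

\begin{lemma}\label{lem:sound}
For all $x,y\in X$, we have $\widehat d(x,y)\ge d(x,y,F)$.
\end{lemma}

\begin{proof}
It suffices to consider one edge $\{z(I),z(I')\}$ of finite weight, added at scale $\ell$. By Lemma~\ref{lem:tz}, its weight is at least the length of an $I$-$I'$-walk avoiding $Y$ in the colored graph of a clean selection. No node of this walk stands for a vertex of $F$, so all its edges come from edges of $G-F$.

Two consecutive edges that meet in a colored node share a vertex of $G$. If they meet in a terminal, then by (c) we can link them in $G-F$ at cost at most $2\kappa r_\ell=\rho_\ell$. In the same way we link $z(I)$ to the first edge and the last edge to $z(I')$. Each link is paid for by the additional weight $\rho_\ell$ of an edge at that terminal.
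\end{proof}

For the upper bound, we first treat the parts of a path that lie between active ports.

\begin{lemma}\label{lem:gap}
Let $I,I'$ be active at scale $\ell$. Let $Q$ be a path in $G-F$ from a vertex of $I$ to a vertex of $I'$ with $0<|Q|<2\ell$. If no inner vertex of $Q$ lies in a port that is active at scale $\ell$, then
\[
\widehat d(z(I),z(I'))\le(2k-1)(|Q|+2\rho_\ell).
\]
\end{lemma}

\begin{proof}
We may assume $I\ne I'$. Consider the colored graph $H$ of a clean selection that contains both ports, and let $M\subseteq M_\ell$ be the set reported by its data structure.

Split the inner vertices of $Q$ greedily into maximal subpaths of length at most $r_\ell$. Every subpath but the last, together with the edge that follows it, is longer than $r_\ell$. So there are at most $|Q|/r_\ell+1\le h-1$ subpaths. By (b), each of them is contained in a cluster $C$ whose core it meets. This cluster is not in $M_\ell$, since otherwise (d) would put an inner vertex of $Q$ into an active port.

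Map every vertex $v$ of a subpath to the node $(v,C)$ of its cluster, and map the two ends of $Q$ to $I$ and $I'$. The result is a walk in $H$ that avoids $M$, has at most $h$ switches, and has length $|Q|+2\rho_\ell$. By Lemma~\ref{lem:tz}, Step~3 adds an edge of the claimed weight.
\end{proof}

\begin{lemma}\label{lem:stretch}
Let $x,y\in X$ and let $j\ge0$ be an integer with $d(x,y,F)<(4/3)^j$. Then
\[
\widehat d(x,y)\le(2k-1)(1+4\eta)^j\,d(x,y,F).
\]
\end{lemma}

\begin{proof}
We use induction on $j$ and write $d=d(x,y,F)$. If $x=y$, there is nothing to prove. Otherwise $d\ge1$, and so $j\ge1$. Choose the scale $\ell$ with $\ell\le d<2\ell$, and note that $\rho_\ell\le\eta d\le d/4$.

Let $P$ be a shortest $x$-$y$-path in $G-F$. Call a vertex of $P$ \emph{covered} if it lies in a port that is active at scale $\ell$. Both $x$ and $y$ are covered by their trivial ports. Let $p$ be the last covered vertex with $|P[x..p]|\le d/2$, and let $p'$ be the next covered vertex after $p$. Then $|P[p'..y]|<d/2$. Take active ports containing $p$ and $p'$, and let $z,z'\in X$ be their representatives. Lemma~\ref{lem:gap} gives
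\[
\widehat d(z,z')\le(2k-1)\bigl(|P[p..p']|+2\rho_\ell\bigr).
\]
The pivots $z$ and $z'$ need not lie on $P$, but by (c) they satisfy
\[
d(x,z,F)\le|P[x..p]|+\rho_\ell
\qquad\text{and}\qquad
d(z',y,F)\le|P[p'..y]|+\rho_\ell.
\]
Both values are at most $3d/4<(4/3)^{j-1}$, so the induction hypothesis applies to the pairs $(x,z)$ and $(z',y)$. Adding up the three parts, we get
\[
\widehat d(x,y)\le(2k-1)(1+4\eta)^{j-1}(d+4\rho_\ell)\le(2k-1)(1+4\eta)^j\,d.\qedhere
\]
\end{proof}

Every finite distance in $G-F$ is less than $nW\le(4/3)^J$, and $(1+4\eta)^J\le e^{\eps/2}\le1+\eps$. Lemmas~\ref{lem:sound} and~\ref{lem:stretch} thus show that the oracle has stretch $(2k-1)(1+\eps)$. This proves Theorem~\ref{thm:main} for vertex failures.

\section{Edge Failures}\label{sec:edge}

The usual reduction to vertex failures subdivides every edge. It would replace $n$ by $m$ in the space bound, so we let the edges at a vertex share their subdivision vertices.

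\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:hash} to the universe $\binom V2$ and $f$ pairs. We define a graph $G'$. For every vertex $u\in V$, every map $\varphi$ of the family, and every value $i$, it has a \emph{copy} $u_{\varphi,i}$ that is joined to $u$ by an edge of weight $\eps/6$. For every edge $e=\{u,v\}$ of $G$ and every $\varphi$, it has an edge of weight $w(e)$ between $u_{\varphi,\varphi(e)}$ and $v_{\varphi,\varphi(e)}$. There are no other edges.

A set $F$ of failures in $G$ is translated to a set $F'$ of vertices of $G'$. A failing vertex is replaced by itself and all its copies. A failing edge $e=\{u,v\}$ is replaced by the copies $u_{\varphi,\varphi(e)}$ and $v_{\varphi,\varphi(e)}$ for all $\varphi$.

Every walk in $G'-F'$ projects to a walk in $G-F$ that is not longer. Conversely, let $e=\{u,v\}$ be an edge of $G-F$. Some $\varphi$ separates $e$ from all failing edges. The path $(u,\,u_{\varphi,\varphi(e)},\,v_{\varphi,\varphi(e)},\,v)$ then exists in $G'-F'$ and has length $w(e)+\eps/3\le(1+\eps/3)\,w(e)$. So $G'-F'$ approximates the distances of $G-F$ within a factor $1+\eps/3$.

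The graph $G'$ has $\Otilde(f^2n)$ vertices and $\Otilde(f^2m)$ edges, and $|F'|=\Otilde(f^3)$. After scaling, its weights lie in $[1,6W/\eps]$. We build the oracle of Section~\ref{sec:vertex} for $G'$ with the parameters $\eps/3$ and $\delta/2$. Let $\alpha'$ be the exponent obtained there. If $\alpha$ is a sufficiently small constant fraction of $\min\{\alpha',\delta\}$, the assumptions of that section are met, and the larger graph costs at most a factor $n^{\delta/2}$ in each bound. The stretch is $(2k-1)(1+\eps/3)^2\le(2k-1)(1+\eps)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
We may assume $\eps\le1$ and $\delta\le1/2$. If $f\le n^{\alpha}$, apply Theorem~\ref{thm:main} with $\eps/(2k-1)$ in place of $\eps$. Otherwise, store $G$ and answer queries with Dijkstra's algorithm. This takes space and time $O(n^2)=O(f^{2/\alpha})$, so $c=2/\alpha$ suffices. If $f=n^{o(1)}$, then for every fixed $\delta$ the theorem applies to all sufficiently large $n$, and we let $\delta$ tend to $0$ slowly enough.
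\end{proof}

\end{document}
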